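\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{The quantum orbit method for compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A simply connected compact symmetric space $U/K$ inherits a Poisson structure from the Bruhat-Poisson bracket on $U$, and it is quantized by Letzter's coideal subalgebras. We prove, in all types and for all $0<q<1$, that the irreducible $*$-representations of the quantized function algebra correspond bijectively to the symplectic leaves. We deduce that the algebra is spanned by coordinates built from the universal $K$-matrix, also in the five exceptional types left open by De Commer and Matassa. The classification extends to symmetric subgroups of Levi subgroups. In that form it contains the correspondences of Stokman for generalized flag manifolds and of Neshveyev and Tuset for Poisson-Lie stabilizers.
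\end{abstract}
\maketitle

\section{Introduction}

For a quantized Poisson homogeneous space, the orbit method asks for a bijection between irreducible $*$-representations and symplectic leaves. Soibel'man \cite{S} found one for a compact simply connected group $U$ with its Bruhat-Poisson structure. Generalized flag manifolds were treated by Stokman and Dijkhuizen \cite{SD} and by Stokman \cite{St}, who also showed that their quantized function algebras are generated by products of quantum Pl\"ucker coordinates. Neshveyev and Tuset \cite{NT} extended both results to $U/K$ for every closed Poisson-Lie subgroup $K$, and determined the topology of the spectrum.

The Poisson structure already descends to $U/K$ when $K$ is coisotropic. The main examples are symmetric subgroups \cite{FL}, which are quantized by Letzter's coideal subalgebras \cite{L1}. There is then no quantum subgroup, and Soibel'man's representations no longer restrict to multiples of irreducible ones. The basic example is due to Podle\'s \cite{P}. The closest general results are those of De Commer and Moore \cite{DMo1,DMo2} and Moore \cite{Mo}, which classify the irreducible $*$-representations of the reflection equation algebra of $\mathrm{GL}(N)$. The quantized complex Grassmannians are quotients of that algebra. A counterpart of the problem at roots of unity is studied in \cite{SZ}.

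We establish the orbit method for every simply connected compact symmetric space (Theorem \ref{main}), and construct all the representations. We also show that $\C_q[U/K]$ is spanned by $K$-matrix coordinates (Theorem \ref{algthm}), the analogue of the main algebraic theorem of \cite{St}. For coideals without parameters De Commer and Matassa \cite{DM} proved this outside the types EIII, EIV, EVI, EVII and EIX. The last section treats a class of coisotropic subgroups containing both the symmetric subgroups and the closed Poisson-Lie subgroups (Theorem \ref{levi}). We do not describe the topology of the spectrum.

The classifying invariant is a root-theoretic version of the {\it shape} of \cite{DMo2}, and is built from $q$-commuting extremal coefficients as in \cite{S}. The effect of tensoring with $\SU(2)$-representations on shapes was studied for $\mathrm{GL}(N)$ in \cite{Mo}, and our induction follows the orbit combinatorics of Richardson and Springer \cite{RS}. The main new step is a $C^*$-algebraic descent argument (Proposition \ref{descent}), which replaces highest weight theory. Algebraic generators are then obtained by the Stone-Weierstrass argument of \cite{St}.

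\section{$K$-matrix coordinates on quantized symmetric spaces}

We first parametrize the symplectic leaves, and then introduce the quantized function algebras. Throughout, $x\sim y$ means that $x=cy$ for some $c>0$.

\subsection{Structure theory.}\label{structure}
Let $U$ be a compact, connected, simply connected semisimple Lie group with complexification $G$ and maximal torus $T$. We write $\Sigma=\{\alpha_1,\dots,\alpha_r\}$ for the simple roots, identified with their indices, $\varpi_i$ for the fundamental weights, $P$ and $Q$ for the weight and root lattices, $\le$ for the dominance order and $W$ for the Weyl group. The form $(\cdot,\cdot)$ comes from the Killing form, and $t^\mu$ is the value of $\mu\in P$ at $t\in T$. Let $\SU(2)_i\subseteq U$ be the subgroup attached to $\alpha_i$ and $T_i=T\cap\SU(2)_i$. When an index $i$ is fixed we abbreviate
\[
\alpha=\alpha_i,\qquad s=s_i,\qquad \varpi=\varpi_i,\qquad \gamma=\varpi+s\varpi .
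\]
The weight $\gamma$ is a nonnegative integral combination of the $\varpi_j$ with $j\ne i$.

Let $V(\lambda)$ be the irreducible unitary module with highest weight $\lambda\in P^+$ and unit highest weight vector $v_\lambda$. The unit extremal vectors $v_\mu$ ($\mu\in W\lambda$) are normalized by $v_{s_i\mu}\sim F_i^mv_\mu$ for $m=(\mu,\alpha_i^\vee)\ge0$, where $F_i$ is the lowering Chevalley generator. This is consistent by the Verma identities.

Fix a Satake diagram $(X,\tau)$ and put $\Theta=-w_X\tau$. Then $\Theta$ fixes the simple roots in $X$ and makes the others negative. An involution $\theta$ of $U$ {\it belongs to} $(X,\tau)$ if it preserves $T$, induces $\Theta$, and is trivial on $\SU(2)_j$ for $j\in X$. Every involution is conjugate to one of this kind \cite[sect. 2]{K1}. Two involutions belonging to $(X,\tau)$ are $T$-conjugate. Indeed, they differ by some $\Ad(t)$ with $t^{\alpha_j}=1$ for $j\in X$ and $t^{\tau\alpha_i}=t^{\alpha_i}$ for all $i$, and a square root of $t$ with the same properties conjugates one into the other.

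Put $K=U^\theta$. Let $g\mapsto g^*$ be the antiholomorphic extension to $G$ of the inversion of $U$, and let $G_0=\{g\mid g\theta(g^*)=1\}$. Foth and Lu \cite{FL} showed that the Bruhat-Poisson structure descends to $U/K$, and that the symplectic leaves are the nonempty intersections of $U/K\subseteq G/G_0$ with the orbits of $U^\vee=\exp(\sqrt{-1}\,\mathfrak t)N_-$. Here $N_-$ is the negative maximal unipotent subgroup. (The automorphism $g\mapsto (g^*)^{-1}$ shows that $N_+$ gives the same intersections.)

Let $\delta$ be the involutive diagram automorphism with $\Theta\in W\delta$. The length $l(\sigma)$ and the Bruhat order are transported from $W$ to $W\delta$. Elements of the coset $U\delta\subseteq U\rtimes\langle\delta\rangle$ map $V(\lambda)$ to $V(\delta\lambda)$, with $\delta v_\lambda=v_{\delta\lambda}$, and are determined by their action on the $v_{\varpi_j}$. Each $n\in U\delta$ normalizing $T$ is uniquely of the form
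\[
n=[\sigma,t],\qquad nv_\lambda=t^\lambda v_{\sigma\lambda}\quad(\lambda\in P^+),
\]
with $\sigma\in W\delta$ and $t\in T$. Applying the case $q=1$ of Lemma \ref{sign} below to $nv_\gamma=t^\gamma v_{\sigma\gamma}$ gives
\begin{equation}\label{clsign}
nv_{s\varpi}=\pm\, t^{s\varpi}v_{\sigma s\varpi},\qquad\text{with the sign of the root }\sigma\alpha .
\end{equation}
In particular, if $\sigma\alpha=\alpha$, then $\Ad(n)$ acts on the root space of $\alpha$ by $t^\alpha$.

Write $\theta=\Ad(n_0)$ with $n_0\in U\delta$. The map $gK\mapsto gn_0g^{-1}$ identifies $U/K$ with the $U$-conjugacy class of $n_0$. Let $\cN$ be the set of elements of this class that normalize $T$.

\begin{Def}
Let $n=[\sigma,t]$ with $\sigma^2=1$. An index $i$ is an {\em ascent} of $n$ if $\sigma\alpha<0$. The ascent is {\em real} if $\sigma\alpha=-\alpha$, and {\em complex} otherwise. The index is {\em compact} if $\sigma\alpha=\alpha$ and $t^\alpha=1$. All remaining indices are {\em descents}.

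At a complex ascent, $n$ has one {\em successor}, namely $g_ing_i^{-1}$ with $g_i=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in\SU(2)_i$. At a real ascent it has two successors $[\sigma s,t_\pm]$, where $t_\pm^{\varpi_j}=t^{\varpi_j}$ for $j\ne i$, and $t_\pm^{\varpi}=\pm\zeta$ with $\zeta^2=-t^\gamma$.
\end{Def}
Passing to a successor strictly decreases $l(\sigma)$.

\begin{prop}\label{classical}
{\bf (a)} Every symplectic leaf of $U/K$ contains exactly one point of $\cN$.

{\bf (b)} The successors of $n$ at $i$ are $\SU(2)_i$-conjugate to $n$. If $i$ is a descent of $n=[\sigma,t]\in\cN$, then $n$ is a successor at $i$ of some $n'\in\cN$. This $n'$ is unique if $\sigma\alpha\neq\alpha$, and unique up to $T_i$-conjugacy if $\sigma\alpha=\alpha$.

{\bf (c)} An element of $\cN$ without descents is $T$-conjugate to $n_0$.
\end{prop}
\begin{proof}
{\bf (a)} Embed $G/G_0$ in $G\delta$ by $gG_0\mapsto gn_0g^*$. If $n,n'\in\cN$ and $n'=gng^*$ with $g\in U^\vee$, then $n'v_\lambda$ is a positive multiple of $nv_\lambda$ plus vectors of lower weight. Hence $n'=n$. Next, every Borel subgroup is $G_0$-conjugate to one containing a Cartan subgroup stable under $\theta$ and $*$, see \cite{Ma}. As $G=U^\vee U$, every $U^\vee$-orbit therefore contains a point $gG_0$ such that $g\in U$ and $g^{-1}Tg$ is $\theta$-stable. This says that $gn_0g^{-1}\in\cN$.

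{\bf (b)} At a real ascent, \eqref{clsign} shows that $n$ maps the span of $v_\varpi,v_{s\varpi}$ to the span of $v_{\sigma s\varpi},v_{\sigma\varpi}$ with matrix $\left(\begin{smallmatrix}0&-t^{s\varpi}\\ t^\varpi&0\end{smallmatrix}\right)$. Its eigenvalues are $\pm\zeta$, and $\SU(2)_i$ fixes $v_{\varpi_j}$ and $v_{\sigma\varpi_j}$ for $j\ne i$. Diagonalizing the matrix thus gives the two successors.

Now let $i$ be a descent. If $\sigma\alpha\ne\alpha$, then $n'=g_i^{-1}ng_i$. If $\sigma\alpha=\alpha$, then $t^\alpha=-1$, since $\Ad(n)$ is an involution. The possible $n'$ are then the $[\sigma s,t']$ with $t'^{\varpi_j}=t^{\varpi_j}$ for $j\neq i$, and these form one $T_i$-orbit.

{\bf (c)} Let $n=gn_0g^{-1}$ have no descents. Then $\Ad(n)$ is trivial on the subgroup generated by the $\SU(2)_j$ with $j$ compact, and it makes all positive roots outside this subgroup negative. So its $(-1)$-eigenspace in $\mathfrak t$ is maximal abelian in its $(-1)$-eigenspace in $\mathfrak u$, and the positive system is compatible with an ordering of the restricted roots. Hence both $(T,\Sigma)$ and its conjugate by $g^{-1}$ have these two properties with respect to $\theta$. Any two such pairs are $K$-conjugate: conjugate the maximal abelian subspaces, then their chambers, and finally use the centralizer \cite[Ch. V, VII]{H}. Thus $g\in TK$.
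\end{proof}

\subsection{Quantum groups.}
Fix $0<q<1$ and put $q_i=q^{(\alpha_i,\alpha_i)/2}$. We use the Hopf $*$-algebra $U_q(\mathfrak g)$ with generators $E_i,F_i,K_i^{\pm1}$ and
\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i,\qquad E_i^*=F_iK_i .
\]
The subalgebras generated by the $E_i$ and by the $F_i$ are $U^+$ and $U^-$. Modules are finite dimensional, unitary and $P$-weighted. The symbols $V(\lambda)$ and $v_\mu$ now also denote the quantum analogues, and $\xi,\eta$ always denote weight vectors. We write $V^\delta$ for $V$ twisted by $\delta$, and identify $V(\lambda)^\delta$ with $V(\delta\lambda)$ by matching the highest weight vectors.

We use the universal $R$-matrix
\[
\cR=q^{(\wt\otimes\wt)}\sum_{\beta\in Q^+}\cR_\beta,\qquad \cR_\beta\in U^-_{-\beta}\otimes U^+_\beta,\qquad \cR_0=1,\qquad \cR_{\alpha_i}=(q_i-q_i^{-1})F_i\otimes E_i .
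\]
It satisfies $\cR\Delta=\Delta^{\rm op}\cR$ and $\cR^*=\cR_{21}$.

Embed $V(\lambda+\mu)$ in $V(\lambda)\otimes V(\mu)$ by $v_{\lambda+\mu}=v_\lambda\otimes v_\mu$. Embed $V(\gamma)$ in $V(\varpi)^{\otimes 2}$ by $v_\gamma\sim v_\varpi\otimes v_{s\varpi}-q_i\,v_{s\varpi}\otimes v_\varpi$. The next lemma is the computation behind the quantum determinantal identities of \cite{BZ}.

\begin{lem}\label{sign}
Let $0<q\le1$ and $\sigma\in W\delta$. Then $v_{\sigma(\lambda+\mu)}=v_{\sigma\lambda}\otimes v_{\sigma\mu}$, and
\[
v_{\sigma\gamma}=\pm\bigl(c_1\,v_{\sigma\varpi}\otimes v_{\sigma s\varpi}-c_2\,v_{\sigma s\varpi}\otimes v_{\sigma\varpi}\bigr),\qquad c_1,c_2>0,
\]
with the sign of the root $\sigma\alpha$.
\end{lem}
\begin{proof}
If $v,v'$ are extremal vectors whose weights pair with $\alpha_j^\vee$ to $m,m'\ge0$, then $F_j^{m+m'}(v\otimes v')\sim F_j^mv\otimes F_j^{m'}v'$. Apply this along a reduced expression of $\sigma$. For the second formula we may assume $\sigma\alpha>0$, replacing $\sigma$ by $\sigma s$ otherwise. The expression then stays reduced when $s$ is appended, so $m,m'\ge0$ at each step.
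\end{proof}

Let $\C_q[U]$ be the Hopf $*$-algebra spanned by the coefficients $u(\xi,\eta)=\langle\,\cdot\,\eta,\xi\rangle$ of the unitary corepresentations $u_V\in\operatorname{End}(V)\otimes\C_q[U]$. The right regular action is $(x\cdot y)(y')=x(yy')$, and $x^*\cdot y=(x\cdot S(y)^*)^*$. We say that $x$ has {\it weight} $\nu$ if $x\cdot K_j=q^{(\nu,\alpha_j)}x$ for all $j$.

\subsection{Quantized symmetric spaces and $K$-matrix coordinates.}
Let $\cB\subseteq U_q(\mathfrak g)$ be one of Letzter's right coideal subalgebras for $(X,\tau)$, see \cite{L1,K1}. It is generated by $E_j,F_j$ $(j\in X)$, the $K_\mu$ with $\mu\in Q$ and $\Theta\mu=\mu$, and elements
\[
F_i+c_i\theta_q(F_iK_i)K_i^{-1}+c_i'K_i^{-1}\qquad(i\notin X),
\]
where $\theta_q(F_iK_i)\in U^+$ and $c_i,c'_i$ are parameters. We allow all the parameters for which $\cB$ is shown to be $*$-invariant in \cite[sect. 3]{DNTY}. This includes the one-parameter families of the Hermitean types. Induction on the height of weights shows that $V(\lambda)=\cB v_\lambda$. We need two further known facts.

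\begin{thm}\label{known}
{\bf (a)} $V(\lambda)$ has a nonzero $\cB$-fixed vector whenever its classical limit has a nonzero $K$-fixed vector. These $\lambda$ span the $(-1)$-eigenspace of $\Theta$.

{\bf (b)} There is a {\em $K$-matrix}, that is, a natural family of $\cB$-linear isomorphisms $k_V:V\to V^\delta$ such that
\begin{enumerate}
\item[(K1)] $k_{V\otimes V'}=k_1\cR_{21}k_2\cR$;
\item[(K2)] $\cR_{21}k_2\cR:M\otimes V\to M\otimes V^\delta$ is natural with respect to all $\cB$-linear maps in the variable $M$.
\end{enumerate}
\end{thm}
Part (a) is the existence half of Letzter's Cartan-Helgason theorem \cite[sect. 3]{L2}. It passes from generic to numerical $q$, because a linear system with a nonzero solution keeps one under specialization. Part (b) expresses that the $\cB$-modules form a ribbon $\delta$-braided module category. This is due to Balagovi\'c and Kolb \cite{BK,K2}; for $0<q<1$ and the allowed parameters see \cite[sect. 3]{DNTY}, in particular Theorem 3.14 there. Inverting a ribbon braid gives one for the inverse braiding, so the choice of $R$-matrix is immaterial.

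\begin{Def}
{\bf (a)} $\C_q[U/K]$ is the span of the $u(\xi,m)$ with $m$ a $\cB$-fixed vector.

{\bf (b)} Put $Z_V=u_{V^\delta}k_Vu_V^*$. Its coefficients $Z(\xi,\eta)$, for $\xi\in V^\delta$ and $\eta\in V$, are the {\em $K$-matrix coordinates}. They generate a $*$-algebra $\mathbb A$.
\end{Def}
For any $\cB$-linear map $f:V\to V'$, the matrix $u_{V'}fu_V^*$ is the function $y\mapsto y_{(1)}fS(y_{(2)})$, so its coefficients lie in $\C_q[U/K]$. As $f^*$ is $\cB$-linear too, $\mathbb A\subseteq\C_q[U/K]$ are left coideal $*$-subalgebras of $\C_q[U]$. The coordinate $Z(\xi,\eta)$ has weight $\wt\xi-\wt\eta$.

Let $m\in M$ be $\cB$-fixed and $\mathbf x=u_Mm$. By (K2) we have $\cR_{21}k_2\cR(m\otimes v)=m\otimes kv$. Combining this and (K1) with $\cR u_1u_2=u_2u_1\cR$ gives
\begin{equation}\label{matrix}
\mathbf x_1Z_2=\cR_{21}Z_2\cR\,\mathbf x_1,\qquad Z_{V\otimes V'}=Z_1\cR_{21}Z_2\cR .
\end{equation}
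Write $\cR=\sum r'\otimes r''=\sum\tilde r'\otimes\tilde r''$. In coefficients, for $x\in\C_q[U/K]$,
\begin{align}
x\,Z(\xi,\eta)&=\sum Z(\tilde r'^*\xi,r''\eta)\,(x\cdot\tilde r''r'),\label{comm}\\
Z(\xi'\otimes\xi,\eta'\otimes\eta)&=\sum Z(\xi',\tilde r''r'\eta')\,Z(\tilde r'^*\xi,r''\eta).\label{prod}
\end{align}
Apart from their Cartan parts, both $\tilde r'^*$ and $r''$ are raising operators. So \eqref{prod} is triangular, and downward induction on $\wt\xi+\wt\eta$ shows that the coordinates span an algebra.

\begin{thm}\label{algthm}
$\C_q[U/K]$ is spanned by the $K$-matrix coordinates. It is generated as an algebra by the coefficients of $Z_{V(\varpi_1)},\dots,Z_{V(\varpi_r)}$.
\end{thm}

\subsection{Towards a proof of Theorem \ref{algthm}.}\label{towards}
The $C^*$-envelope $C_q(U)$ of $\C_q[U]$ is of type I \cite{S}, and its Haar state $h$ is faithful. Closures in $C_q(U)$ are denoted by a bar. The following lemma is well known, see \cite[Rem. 2.1]{NT}.

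\begin{lem}\label{extend}
Every $*$-representation $\rho$ of a left coideal $*$-subalgebra $A\subseteq\C_q[U]$ extends to $\bar A$.
\end{lem}
\begin{proof}
Put $\Phi=(\id\otimes\rho)\Delta$. Then $(h\otimes\id)\Phi(x)=h(x)1$. Since $h$ and $h\otimes\id$ are faithful, $\|\Phi(x)\|=\lim_j h((x^*x)^j)^{1/2j}=\|x\|$. Now apply the counit to the first leg.
\end{proof}

\begin{lem}\label{rich}
The irreducible $*$-representations of $\C_q[U/K]$ remain irreducible on $\mathbb A$, and inequivalent ones remain inequivalent. The span of the $K$-matrix coordinates is $*$-invariant.
\end{lem}
This lemma is proved in the next section. It implies Theorem \ref{algthm} by the argument of \cite[sect. 2.4]{St}. The Stone-Weierstrass theorem for type I $C^*$-algebras \cite[Prop. 11.1.6]{D} shows that $\mathbb A$ is dense in $\C_q[U/K]$. The projections onto the Peter-Weyl components are continuous, have finite rank and preserve left coideals. Hence $\mathbb A=\C_q[U/K]$. By the second part of the lemma, $\mathbb A$ is the span of the coordinates. The assertion about generators follows from \eqref{matrix}.

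\section{Irreducible $*$-representations}

Representations are $*$-representations by bounded operators on separable Hilbert spaces, and $\pi*\rho=(\pi\otimes\rho)\Delta$. Each $t\in T$ defines a character $\chi_t$ of $\C_q[U]$ by $\chi_t(u_V)=t$. Thus $(\chi_t*\rho)(x)=t^\nu\rho(x)$ if $x$ has weight $\nu$.

\subsection{The fundamental $*$-representation of $\C_p[\SU(2)]$.}
Let $0<p<1$. The coefficients $u_{kl}$ of the two-dimensional module act on the standard basis of $l_2=l_2(\mathbb Z_+)$ by
\begin{equation}\label{su2}
u_{11}\varepsilon_j=\sqrt{1-p^{2j}}\,\varepsilon_{j-1},\quad u_{12}\varepsilon_j=p^{j+1}\varepsilon_j,\quad u_{21}\varepsilon_j=-p^j\varepsilon_j,\quad u_{22}=u_{11}^*.
\end{equation}
Call this representation $\pi$. The irreducible representations of $\C_p[\SU(2)]$ are the $\chi_z$ and the $\pi*\chi_z\simeq\chi_{z^{-1}}*\pi$.

In $\pi*\pi$ the element $u_{12}$ acts injectively. Indeed, a vector $(\psi_{jk})$ in its kernel satisfies $\psi_{j+1,0}=0$ and
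\[
p^{k+2}\sqrt{1-p^{2j+2}}\,\psi_{j+1,k+1}=-p^{j+1}\sqrt{1-p^{2k+2}}\,\psi_{jk}.
\]
Thus $\psi_{jk}=0$ for $j>k$, and $|\psi_{j+1,k+1}|\ge|\psi_{jk}|$ for $j\le k$, so $\psi=0$. It follows that
\begin{equation}\label{pipi}
\pi*\pi\simeq\chi*\pi,\qquad\text{with $\chi$ a direct integral of characters.}
\end{equation}

\subsection{Representations of $\C_q[U]$.}
Let $\phi_i^*:\C_q[U]\to\C_{q_i}[\SU(2)]$ be the restriction map and $\pi_i=\pi\circ\phi_i^*$. Then $\pi_i*\chi_t\simeq\chi_{s_i(t)}*\pi_i$. By \cite{S}, the irreducible representations of $\C_q[U]$ are the $\pi_w*\chi_t$, where $\pi_w=\pi_{i_1}*\dots*\pi_{i_l}$ for a reduced expression of $w\in W$. In the next two lemmas $A$ is any left coideal $*$-subalgebra of $\C_q[U]$.

\begin{lem}\label{slice}
Let $\pi'$ and $\rho$ be representations of $\C_q[U]$ and $A$, and let $\Gamma$ and $\Pi$ be operators on the spaces of $\rho$ and $\pi'*\rho$. If $[1\otimes\Gamma,(\pi'*\rho)(x)]\Pi=0$ for all $x\in A$, then $(1\otimes[\Gamma,\rho(x)])\Pi=0$ for all $x\in A$.
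\end{lem}
\begin{proof}
$A$ is spanned by the entries of columns $\mathbf x=u_Mm\in M\otimes A$. We have $(\pi'*\rho)(\mathbf x)=\pi'(u_M)\rho(\mathbf x)$, and $\pi'(u_M)$ is a unitary commuting with $1\otimes\Gamma$.
\end{proof}

For a closed ideal $I\subseteq\bar A$, let $I_i$ be the kernel of the map
\[
\bar A\to C_{q_i}(\SU(2))\otimes\bar A/I
\]
induced by $(\phi_i^*\otimes\id)\Delta$.

\begin{lem}\label{moves}
{\bf (a)} An irreducible representation vanishing on $I_i$ is contained in $\chi_z*\rho'$ or in $\pi_i*\chi_z*\rho'$, with $z\in T_i$ and with $\rho'$ irreducible and vanishing on $I$.

{\bf (b)} Every irreducible representation of $A$ is obtained from the counit $\epsilon$ by finitely many {\em moves}. A move replaces $\rho$ by some $\chi_t*\rho$, or by an irreducible subrepresentation of some $\pi_i*\rho$.
\end{lem}
\begin{proof}
An irreducible representation of a $C^*$-subalgebra is contained in the restriction of an irreducible representation of the ambient algebra \cite[Prop. 2.10.2]{D}. Since $C_{q_i}(\SU(2))$ is of type I, the irreducible representations of the tensor product above are tensor products. This proves (a). For the same reason each irreducible representation of $A$ vanishes on the kernel of some $\pi_{i_1}*\dots*\pi_{i_l}*\chi_t$. Now (b) follows by induction on $l$, applying (a) with $i=i_1$ and $I=\bar A\cap\ker(\pi_{i_2}*\dots*\chi_t)$.
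\end{proof}

\subsection{Shapes.}
For the rest of this section $A$ is either $\mathbb A$ or $\C_q[U/K]$. Given a representation $\rho$ of $A$ on a Hilbert space $H$, we omit $\rho$ from the notation for operators.

Call $Z(\xi,\eta)$ a {\it corner} if $Z(E\xi,E'\eta)=0$ in $\rho$ for all monomials $E,E'$ in the $E_j$, not both equal to $1$. For a corner, \eqref{comm} and \eqref{prod} reduce to
\begin{align}
x\,Z(\xi,\eta)&=q^{(\nu,\wt\xi+\wt\eta)}Z(\xi,\eta)\,x\qquad(x\in A\text{ of weight }\nu),\label{qcomm}\\
Z(\xi'\otimes\xi,\eta'\otimes\eta)&\sim Z(\xi',\eta')Z(\xi,\eta).\label{qprod}
\end{align}
Relation \eqref{qprod} also holds whenever $\eta$ and $\eta'$ are highest weight vectors. By \eqref{qcomm}, a corner is a normal operator if $\wt\xi$ and $\wt\eta$ have equal length. Applying \eqref{qcomm} twice shows that two corners $Z(\xi,\eta)$ and $Z(\xi',\eta')$ with nonzero product satisfy
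\begin{equation}\label{isom}
(\wt\xi,\wt\xi')=(\wt\eta,\wt\eta').
\end{equation}

\begin{Def}
The representation $\rho$ has {\em shape} $n=[\sigma,t]$ if, for all $\lambda\in P^+$, we have $Z(\xi,v_\lambda)=0$ unless $\wt\xi\le\sigma\lambda$, and
\[
a_\lambda:=Z(v_{\sigma\lambda},v_\lambda)
\]
is $t^\lambda$ times an injective positive operator.
\end{Def}
By \eqref{qcomm}, \eqref{qprod} and Lemma \ref{sign}, it suffices to check this for the fundamental weights. If $\rho$ has shape $n$, then $\chi_z*\rho$ has shape $znz^{-1}$.

\begin{prop}\label{shape}
{\bf (a)} Every irreducible representation $\rho$ of $A$ has a shape $n(\rho)$.

{\bf (b)} If $\rho$ has shape $[\sigma,t]$, then $\sigma^2=1$ and
\begin{equation}\label{mod}
x\,|a_\lambda|=q^{(\nu,\lambda+\sigma\lambda)}|a_\lambda|\,x\qquad(x\text{ of weight }\nu).
\end{equation}
Moreover, $Z(\xi,\eta)\ne0$ implies that $\sigma$ maps some weight of $U^+\eta$ to a weight of $U^+\xi$.
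\end{prop}
\begin{proof}
{\bf (a)} Since $Z_{V(\lambda)}$ is invertible, some $Z(\xi,v_\lambda)$ is nonzero. If $\wt\xi$ is maximal with this property, we get a corner. Its kernel is invariant by \eqref{qcomm}, so it is injective. By \eqref{isom} the maximal weight $\mu(\lambda)$ is unique, and $(\mu(\lambda),\mu(\lambda'))=(\lambda,\lambda')$ for all $\lambda,\lambda'$. In particular $\mu(\lambda)\in W\delta\lambda$.

Choose $\sigma\in W\delta$ with $\mu(\lambda)=\sigma\lambda$ for one regular $\lambda$. For any $\lambda'$, the element $\sigma^{-1}\mu(\lambda')$ of $W\lambda'$ has the same inner product with $\lambda$ as $\lambda'$ has. Hence $\mu(\lambda')=\sigma\lambda'$.

The operator $a_\lambda$ is normal, and $a_\lambda^*$ satisfies the same relation \eqref{qcomm} as $a_\lambda$. So does $|a_\lambda|$. The polar part of $a_\lambda$ therefore commutes with $\rho(A)$ and is a scalar. It depends multiplicatively on $\lambda$, because $a_{\lambda+\lambda'}\sim a_\lambda a_{\lambda'}$.

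{\bf (b)} Formula \eqref{mod} is \eqref{qcomm}. The corner $a_{\lambda'}$ commutes with the weight zero element $a_\lambda^*a_\lambda$, so $(\sigma\lambda'-\lambda',\lambda+\sigma\lambda)=0$. Thus the orthogonal map $\sigma$ is symmetric, hence an involution. If $Z(\xi,\eta)\neq0$, then some $Z(E\xi,E'\eta)$ is a nonzero corner. Comparing it with all the $a_\lambda$ by \eqref{isom} gives $\wt(E\xi)=\sigma\wt(E'\eta)$.
\end{proof}

We speak of the ascents and descents of $\rho$, meaning those of its shape.

\subsection{Ascents.}\label{secasc}
Let $\rho$ have shape $n=[\sigma,t]$. Fix $i$ and put $p=q_i$. Primes refer to $\pi_i*\rho$, so that $Z'=\pi_i(u)Z\pi_i(u)^*$. Explicitly,
\begin{equation}\label{Zprime}
Z'(\xi,\eta)=\sum\pi_i\bigl(u(\xi,\xi')u(\eta,\eta')^*\bigr)\otimes Z(\xi',\eta'),
\end{equation}
where $\xi'$ and $\eta'$ run over orthonormal weight bases of the $U_p(\mathfrak{sl}_2)$-modules generated by $\xi$ and $\eta$. Let $\sigma^+$ be the shortest of $\sigma,s\sigma,\sigma s,s\sigma s$. It equals $s\sigma s$ at a complex ascent, $\sigma s$ at a real ascent, and $\sigma$ otherwise.

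\begin{lem}\label{bound}
{\bf (a)} $Z(\xi,v_{s\varpi})=0$ unless $\wt\xi\le\max(\sigma\varpi,\sigma s\varpi)$.

{\bf (b)} $Z'(\xi,v_\lambda)=0$ unless $\wt\xi\le\sigma^+\lambda$.
\end{lem}
\begin{proof}
Part (a) follows from Proposition \ref{shape}(b), as $U^+v_{s\varpi}$ is spanned by $v_{s\varpi}$ and $v_\varpi$. In (b) we may take $\lambda$ fundamental. Suppose $Z'(\xi,v_\lambda)\ne0$. By \eqref{Zprime} and Proposition \ref{shape}(b), the space $U^+U_p(\mathfrak{sl}_2)\xi$ contains $v_\mu$ for $\mu=\sigma\lambda$ or $\mu=\sigma s\lambda$. So $\xi$ is not orthogonal to $U_p(\mathfrak{sl}_2)U^-v_\mu=U^-U_p(\mathfrak{sl}_2)v_\mu$, and $\wt\xi\le\max(\mu,s\mu)$. Finally $\max(\mu,s\mu)\le\sigma^+\lambda$, since $\sigma^+$ is the Bruhat minimal element of its double coset.
\end{proof}

Suppose for a moment that $\sigma\alpha=\pm\alpha$. Then $\sigma^+\alpha=\alpha$, so $(v_\varpi,v_{s\varpi})$ and $(v_{\sigma^+\varpi},v_{\sigma^+s\varpi})$ are standard bases $(e_1,e_2)$ of two-dimensional $U_p(\mathfrak{sl}_2)$-modules. Let
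\[
Y=\begin{pmatrix}a&c\\ b&d\end{pmatrix},\qquad Y'=\pi(u)Y\pi(u)^*
\]
be the corresponding blocks of $Z$ and $Z'$. Put $J=Y'_{11}=Z'(v_{\sigma^+\varpi},v_\varpi)$. By \eqref{su2}, the operator $J$ on $l_2\otimes H$ is tridiagonal, with
\[
J_{jj}=(1-p^{2j+2})a+p^{2j+2}d,\qquad J_{j,j+1}=\beta_jc,\qquad J_{j+1,j}=\beta_jb,
\]
where $\beta_j=p^{j+2}\sqrt{1-p^{2j+2}}$. By Lemma \ref{bound}(b), $J$ is a corner, so it is normal. The $(j,j+1)$ entry of $JJ^*=J^*J$ reads
\begin{equation}\label{normal}
J_{jj}b^*+cJ_{j+1,j+1}^*=J_{jj}^*c+b^*J_{j+1,j+1}.
\end{equation}
For $j\ne i$ both $\varpi_j$ and $\sigma\varpi_j$ are orthogonal to $\alpha$, so
\begin{equation}\label{other}
Z'(v_{\sigma^+\varpi_j},v_{\varpi_j})=1\otimes a_{\varpi_j}.
\end{equation}

\begin{prop}\label{ascent}
Let $i$ be an ascent of $\rho$. Then $\pi_i*\rho=\bigoplus_{n'}\rho^{n'}$, where $n'$ runs over the successors of $n$ at $i$, and $\rho^{n'}$ is nonzero of shape $n'$. The decomposition depends only on $\rho|_{\mathbb A}$. Every operator commuting with $\rho^{n'}$ is the restriction of some $1\otimes\Gamma$ with $\Gamma\in\rho(A)'$.

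In particular, $\rho\mapsto\rho^{n'}$ takes inequivalent irreducible representations of shape $n$ to inequivalent irreducible representations.
\end{prop}
\begin{proof}
The last sentence follows by applying the preceding one to $\rho$ and to $\rho_1\oplus\rho_2$.

For fundamental $\lambda$ put $z_\lambda=Z(v_{\sigma s\lambda},v_{s\lambda})$. We claim that $z_\lambda$ is a corner, and is the classical number $\langle nv_{s\lambda},v_{\sigma s\lambda}\rangle$ times an injective positive operator. For $\lambda\ne\varpi$ we have $z_\lambda=a_\lambda$. For $\lambda=\varpi$, both $z_\varpi$ and $Z(v_{\sigma s\varpi},v_\varpi)=0$ are corners, by Lemma \ref{bound}(a) and $\sigma s\varpi>\sigma\varpi$. Evaluate $Z(v_{\sigma\varpi}\otimes v_{\sigma s\varpi},v_\gamma)$ once by Lemma \ref{sign} and once by \eqref{qprod}. This gives $a_\varpi z_\varpi\sim-a_\gamma$. Since $z_\varpi$ commutes with $|a_\varpi|$, the operator $-t^{-s\varpi}z_\varpi$ is positive and injective. The claim now follows from \eqref{clsign}.

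{\it Complex ascents.} Let $\lambda$ be fundamental. The root $s\sigma\alpha$ is negative, so $v_{\sigma s\lambda}$ is a lowest weight vector for $U_p(\mathfrak{sl}_2)$. The corresponding highest weight vector is $v_{\sigma^+\lambda}$. Since $z_\lambda$ is a corner, only one term of \eqref{Zprime} survives:
\[
Z'(v_{\sigma^+\lambda},v_\lambda)=\pi(u_{12})^{m+m'}\otimes z_\lambda,\qquad m=(\sigma^+\lambda,\alpha^\vee),\quad m'=(\lambda,\alpha^\vee).
\]
Classically $g_iv_{s\lambda}=v_\lambda$ and $g_iv_{\sigma s\lambda}=v_{\sigma^+\lambda}$. By the claim and Lemma \ref{bound}(b), $\pi_i*\rho$ has shape $g_ing_i^{-1}$.

As $\sigma\alpha\ne-\alpha$, there is a fundamental $\lambda\ne\varpi$ with $m>0$. For $\xi\in U_p(\mathfrak{sl}_2)v_{\sigma\lambda}$ we have $Z'(\xi,v_\lambda)=\pi_i(u(\xi,v_{\sigma\lambda}))\otimes a_\lambda$. The sum of $Z'(\xi,v_\lambda)^*Z'(\xi,v_\lambda)$ over an orthonormal basis is $1\otimes|a_\lambda|^2$. So an operator commuting with $\pi_i*\rho$ commutes with $1\otimes|a_\lambda|$, and then with all $\pi_i(u(\xi,v_{\sigma\lambda}))\otimes1$ and their adjoints. Among the first legs are nonzero multiples of $\pi(u_{12}^m)$ and $\pi(u_{22}u_{12}^{m-1})$, which generate $\mathcal L(l_2)$ as a von Neumann algebra. The operator is therefore of the form $1\otimes\Gamma$, and $\Gamma\in\rho(A)'$ by Lemma \ref{slice}.

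{\it Real ascents.} Here $a=0$, while $b=a_\varpi$ and $c=z_\varpi$ are corners. The weights of $b,c,d$ are negated by $\sigma$. By \eqref{qcomm}, $b$ and $c$ thus commute with $b,c,d$ and their adjoints. The $(j,j)$ entry of $JJ^*=J^*J$ is
\[
(\beta_{j-1}^2-\beta_j^2)(|b|^2-|c|^2)+p^{4j+4}[d,d^*]=0 .
\]
Dividing by $p^{2j}$ and letting $j\to\infty$ gives $|b|=|c|$. Now divide $Y$, and with it $Y'$ and $J$, by a square root $\zeta$ of $-t^\gamma$. By the claim we then have $c=b^*$, and \eqref{normal} gives $d=d^*$.

Put $C=Y'_{21}$. From \eqref{su2}, from $Y^2=dY+|b|^2$ and from \eqref{qcomm} we obtain
\begin{equation}\label{podles}
Y'_{22}=d-p^{-2}J,\qquad CC^*=|b|^2+p^{-2}J(d-p^{-2}J),\qquad JC=p^2CJ .
\end{equation}
Let $\mathcal D$ be the abelian von Neumann algebra generated by $b$ and $d$, and let $\mathcal P\subseteq\mathcal L(l_2)\bar\otimes\mathcal D$ be the one generated by the entries of $Y'$. By \eqref{podles}, $\mathcal P$ contains $1\otimes\mathcal D$. Disintegrate $\mathcal P$ over $\mathcal D$. In almost every fibre, $b\ne0$ and $d$ are scalars and we have a Podle\'s sphere acting on $l_2$, cf. \cite{P,Ko}. We recall how this action decomposes.

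In such a fibre $J$ is a compact self-adjoint Jacobi operator, so its eigenvalues are simple. We have $\beta_j/\beta_{j-1}\to p$ and $J_{jj}/\beta_{j-1}\to0$. Hence $J\psi=0$ implies $|\psi_{j-1}|\le\kappa\max(|\psi_j|,|\psi_{j+1}|)$ for large $j$, with a fixed $\kappa<1$. A bounded solution must vanish for large $j$, and then identically. So $J$ is injective. Its positive and negative spectral subspaces $l_\pm$ are both nonzero, because $J_{jj}J_{j+1,j+1}<\beta_j^2|b|^2$ for large $j$. They are invariant by \eqref{podles}.

Any nonzero closed invariant subspace of $l_\pm$ contains an eigenvector of $J$ whose eigenvalue has maximal modulus within that subspace. This vector is killed by $C^*$. Its eigenvalue is therefore the unique root of sign $\pm$ of the quadratic polynomial in \eqref{podles}. As that eigenvalue is simple, $l_\pm$ is irreducible.

Return to $l_2\otimes H$. The operator $J$ is injective, and its positive and negative spectral projections $\Pi_\pm$ commute with $\pi_i*\rho$ by \eqref{qcomm}. By Lemma \ref{bound}(b) and \eqref{other}, the two summands have the shapes $[\sigma s,t_\pm]$. The fibrewise result gives $\mathcal P\Pi_\pm=\Pi_\pm(\mathcal L(l_2)\bar\otimes\mathcal D)\Pi_\pm$. An operator commuting with a summand is thus $(1\otimes\Gamma)\Pi_\pm$ with $\Gamma\in\mathcal D'$. Lemma \ref{slice} gives $(1\otimes[\Gamma,\rho(x)])\Pi_\pm=0$. Since $\Pi_\pm$ is nonzero in almost every fibre, $[\Gamma,\rho(x)]=0$.
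\end{proof}

\subsection{Compact indices and descents.}
We keep the notation of section \ref{secasc}.

\begin{lem}\label{imag}
Let $\sigma\alpha=\alpha$. If $i$ is compact, then $\pi_i*\rho$ has shape $n$. Otherwise $b=Z(v_{\sigma s\varpi},v_\varpi)$ is injective.
\end{lem}
\begin{proof}
Divide $Y$ by $t^\varpi$, so that $a$ is positive and injective. By \eqref{qcomm} we have $ab=p^2ba$, $ca=p^2ac$ and $ad=da$. Letting $j\to\infty$ in \eqref{normal} gives $ab^*+ca=ac+b^*a$, whence $c=b^*$.

By Lemma \ref{bound}(a), only the terms $\cR_0$ and $\cR_\alpha$ contribute to \eqref{prod} when all four vectors belong to the bases $(e_1,e_2)$. The corresponding block of $Z_{V(\varpi)^{\otimes 2}}$ is thus a positive multiple of $Y_1\mathsf R_{21}Y_2\mathsf R$, where, omitting tensor signs,
\[
\mathsf R\,e_ke_k=p\,e_ke_k,\qquad \mathsf R\,e_2e_1=e_2e_1,\qquad \mathsf R\,e_1e_2=e_1e_2+(p-p^{-1})e_2e_1 .
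\]
Both $v_\gamma$ and $v_{\sigma\gamma}$ are annihilated by $E_i$ and $F_i$, and by Lemma \ref{sign} both are positive multiples of $\omega=e_1e_2-p\,e_2e_1$. Therefore $Y_1\mathsf R_{21}Y_2\mathsf R\,\omega=\omega D$ with $D\sim t^{-\alpha}|a_\gamma|$. The $e_2e_1$ and $e_1e_2$ components of this identity are
\[
da=p^2bb^*+p^2D,\qquad b^*b=ad+(p^{-2}-1)a^2-D .
\]
They imply
\[
b^*b=p^2bb^*+(p^{-2}-1)a^2-(1-p^2)D .
\]
In particular $D$ is self-adjoint, so $t^\alpha=\pm1$. If $t^\alpha=-1$, the last formula shows that $b$ is injective.

If $t^\alpha=1$, then
\[
\begin{pmatrix}1&0\\0&a\end{pmatrix}Y\begin{pmatrix}1&0\\0&a\end{pmatrix}
=\begin{pmatrix}1\\ p^2b\end{pmatrix}a\begin{pmatrix}1&p^2b^*\end{pmatrix}+\begin{pmatrix}0&0\\0&p^2aD\end{pmatrix}\ge0,
\]
so $Y\ge0$. Moreover $Y$ is injective, since $\begin{pmatrix}-p^2b&a\end{pmatrix}Y=\begin{pmatrix}0&p^2D\end{pmatrix}$ and both $D$ and $a$ are injective. Hence the compression $J$ of $Y'$ is positive and injective. Now use Lemma \ref{bound}(b) and \eqref{other}.
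\end{proof}

Put $\varrho=\varpi_1+\dots+\varpi_r$.

\begin{lem}\label{shift}
Let $i$ be a descent of $\rho$. There is an isometry $v$ of $H$ such that $|a_\varrho|v=\kappa v|a_\varrho|$ with $0<\kappa<1$, and such that $v$ commutes with every $x=x^*\in A$ of weight zero satisfying $x\cdot E_i=0$.
\end{lem}
\begin{proof}
Choose a fundamental weight $\lambda$ with $(\sigma\lambda,\alpha)>0$, taking $\lambda=\varpi$ if $\sigma\alpha=\alpha$ and $\lambda\ne\varpi$ otherwise. Put $b=Z(F_iv_{\sigma\lambda},v_\lambda)$. In \eqref{comm} only two terms survive. For $x$ of weight $\nu$ they give
\begin{equation}\label{bcomm}
xb=\kappa_1\,bx-\kappa_2\,a_\lambda\,(x\cdot E_i),\qquad\kappa_1,\kappa_2>0,
\end{equation}
with $\kappa_1=1$ if $\nu=0$.

If $\sigma\alpha=\alpha$, then $b$ is injective by Lemma \ref{imag}. Otherwise $F_iv_\lambda=0$. From $Z\cdot F_i=F_iZK_i-ZF_iK_i$ and $S(E_i)^*=-F_i$ we then get $b^*\cdot E_i=-(b\cdot F_i)^*\sim-a_\lambda^*$. Taking $x=b^*$ in \eqref{bcomm} gives $b^*b=\kappa_1bb^*+\kappa_3a_\lambda a_\lambda^*$ with $\kappa_3>0$. So $b$ is injective in this case too.

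Let $v$ be the polar part of $b$. By \eqref{mod}, $|a_\varrho|b=\kappa b|a_\varrho|$ with $\kappa=q^{(\alpha+\sigma\alpha,\varrho)}<1$, and the same relation holds for $v$. By \eqref{bcomm}, each $x$ as in the statement commutes with $b$ and $b^*$, hence with $v$.
\end{proof}

\begin{prop}\label{descent}
Let $\rho$ be irreducible with descent $i$. Then $\rho$ is contained in $\pi_i*\rho'$ for some irreducible $\rho'$ with ascent $i$.
\end{prop}
\begin{proof}
Let $I\subseteq\bar A$ be the closed ideal generated by the $Z(\xi,v_\varrho)$ with $\wt\xi\not<\sigma\varrho$. It is invariant under $T$. We claim that $\rho(I_i)=0$.

Let $x\in I_i$ be positive. Apply the Haar state of $C_{q_i}(\SU(2))$ to the first leg of $(\phi_i^*\otimes\id)\Delta(x)$, and average the result over $T$. This produces a positive element $\bar x$, which lies in $I$ by the definition of $I_i$. If $\rho(x)\ne0$ then $\rho(\bar x)\ne0$, because the counit is bounded and the Haar states are faithful. Furthermore, $\bar x$ is a norm limit of self-adjoint elements of $A$ of weight zero that are annihilated by $E_i$. So $\rho(\bar x)$ commutes with the isometry $v$ of Lemma \ref{shift}.

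In $\rho$ the generators of $I$ are multiples of $|a_\varrho|$. By \eqref{mod}, $\rho(I)$ therefore lies in the norm closure of $\rho(A)|a_\varrho|$. Since $\||a_\varrho|v^j\|\le\kappa^j\|a_\varrho\|$, we obtain
\[
\|\rho(\bar x)\|=\|v^j\rho(\bar x)\|=\|\rho(\bar x)v^j\|\to0 .
\]
Thus $\rho(x)=0$, and the claim is proved.

By Lemma \ref{moves}(a), $\rho$ is contained in $\rho'$ or in $\pi_i*\rho'$, where $\rho'$ is irreducible and vanishes on $I$. Its shape $[\sigma',t']$ satisfies $\sigma'\varrho<\sigma\varrho$, which excludes the first alternative. If $i$ were not an ascent of $\rho'$, Lemma \ref{bound}(b) would give $\sigma\varrho\le\sigma'\varrho$, a contradiction.
\end{proof}

\subsection{Representations of $\C_q[U/K]$.}
We start with the counit.

\begin{lem}\label{counit}
The shape $n_0$ of $\epsilon$ is of the form $[\Theta,t_0]$, and $\Ad(n_0)$ is an involution belonging to $(X,\tau)$. For $V=V(\lambda)$, the matrix $Z_{V^\delta}^*$ is a scalar multiple of $Z_V$.
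\end{lem}
\begin{proof}
Let $[\sigma,t_0]$ be the shape of $\epsilon$ on $\C_q[U/K]$, and let $E$ be the span of the weights of those homogeneous $x\in\C_q[U/K]$ with $\epsilon(x)\ne0$. By \eqref{mod} we have $E\subseteq\ker(1+\sigma)$, and the $a_\lambda$ show that equality holds.

On the other hand, $E$ is spanned by the weights of the nonzero components of $\cB$-fixed vectors. These weights lie in $\ker(1+\Theta)$, because $K_\mu\in\cB$ for $\Theta\mu=\mu$. A nonzero fixed vector in $V(\lambda)$ is not orthogonal to the cyclic vector $v_\lambda$. So $E=\ker(1+\Theta)$ by Theorem \ref{known}(a), and $\sigma=\Theta$.

If $\langle kv_\lambda,\xi\rangle\ne0$, then $\beta=\Theta\lambda-\wt\xi$ lies in $Q^+\cap E$. The weight $\Theta\lambda$ exceeds the lowest weight of $V(\delta\lambda)$ by a sum of roots from $X$. Hence $\beta$ is such a sum, so $\Theta\beta=\beta$ and $\beta=0$. Thus $kv_\lambda\in\C v_{\Theta\lambda}$, and this holds for every $K$-matrix.

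The family $k_V^\dagger=(k_{V^\delta})^*$ is again a $K$-matrix. It is $\cB$-linear and satisfies (K2), because $\cB^*=\cB$ and $\cR^*=\cR_{21}$. The adjoint of (K1) is $k^\dagger_{V\otimes V'}=\cR_{21}k_2^\dagger\cR k_1^\dagger$, and (K2) moves $k_1^\dagger$ to the left. Since $v_\lambda$ is cyclic, $k^\dagger=c_\lambda k$ on $V(\lambda)$ for some scalar $c_\lambda$. Hence $Z_{V^\delta}^*=c_\lambda Z_V$. By (K1) we have $c_{\lambda+\mu}=c_\lambda c_\mu$, and $c_\gamma=c_\varpi^2$ for every $i$. So $c$ is a character of $P/Q$.

Starting from $\epsilon$, apply Proposition \ref{ascent} until no ascent is left. We reach a representation whose shape $n=[\delta,t]$ is conjugate to $n_0$. In it $a_{\delta\lambda}^*=c_\lambda a_\lambda$, so $n^2v_\lambda=t^{\lambda+\delta\lambda}v_\lambda=c_\lambda^{-1}v_\lambda$. Thus $n^2$ is central in $U$, and $\Ad(n_0)^2=1$. Finally, Lemma \ref{shift} shows that a one-dimensional representation has no descents. So all $j\in X$ are compact for $n_0$.
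\end{proof}

From now on $\theta=\Ad(n_0)$ and $\cN$ are defined by this element $n_0$. By section \ref{structure}, this only translates the Poisson manifold $U/K$ by an element of $T$.

\begin{lem}\label{stab}
Let $\rho$ be irreducible of shape $[\sigma,t]$. Then $\chi_z*\rho\simeq\rho$ for all $z\in T^\sigma$.
\end{lem}
\begin{proof}
Both representations have the same shape. For $z$ in the identity component of $T^\sigma$, formula \eqref{mod} shows that a product of imaginary powers of the $|a_\lambda|$ is an intertwiner. For general $z$ we use induction on $l(\sigma)$.

If there is a complex ascent $i$, then $\pi_i*\chi_z*\rho\simeq\chi_{s(z)}*\pi_i*\rho\simeq\pi_i*\rho$ by induction. Proposition \ref{ascent} gives $\chi_z*\rho\simeq\rho$.

Otherwise the set $L$ of ascents consists of real ones. Then $\sigma w_L$ preserves the positive roots, so $\sigma=\delta w_L$ and $\delta L=L$. In particular $z^{\varpi_j}=z^{\varpi_{\delta j}}$ for $j\notin L$. Multiplying $z$ by an element $y\sigma(y)$ of the identity component, we may assume $z^{\varpi_j}=1$ for $j\notin L$. Then $z\in\prod_{j\in L}T_j$, on which $\sigma$ acts by inversion. So it suffices to treat $z=-1\in T_j$ with $j\in L$. This element lies in the identity component of $T^{\sigma s_j}$. Hence $\pi_j*\chi_z*\rho\simeq\chi_z*\pi_j*\rho\simeq\pi_j*\rho$, and Proposition \ref{ascent} applies again.
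\end{proof}

\begin{thm}\label{main}
The map $\rho\mapsto n(\rho)$ is a $T$-equivariant bijection from the equivalence classes of irreducible $*$-representations of $\C_q[U/K]$ onto $\cN$, and hence onto the set of symplectic leaves of $U/K$. The representations $\rho_n$ $(n\in\cN)$ are determined recursively by
\[
\rho_{zn_0z^{-1}}=\chi_z\quad(z\in T),\qquad \pi_i*\rho_n\simeq\bigoplus_{n'}\rho_{n'},
\]
where $i$ is an ascent of $n$ and $n'$ runs over the successors of $n$ at $i$.
\end{thm}
\begin{proof}
{\it The shapes lie in $\cN$.} We show that a move preserves the $U$-conjugacy class of the shape $[\sigma,t]$, and that it preserves $\sigma$ unless it is made at an ascent. This is clear for $\chi_z*\rho$. At ascents use Propositions \ref{ascent} and \ref{classical}(b), and at compact indices use Lemma \ref{imag}.

Let $i$ be a descent and let $\rho_1\subseteq\pi_i*\rho$ be irreducible. With $\rho'$ as in Proposition \ref{descent}, $n(\rho)$ is a successor of $n(\rho')$. By \eqref{pipi}, $\rho_1$ is contained in $\chi*\rho''$ for one of the summands $\rho''$ of $\pi_i*\rho'$. Write $\chi$ as a direct integral of characters $\chi_z$ with $z\in T_i$. The polar part of $a_\lambda$ in $\chi*\rho''$ is the polar part in $\rho''$ multiplied by the function $z\mapsto z^{\sigma\lambda-\lambda}$. On $\rho_1$ these polar parts are scalars. So $n(\rho_1)$ is $T_i$-conjugate to the successor $n(\rho'')$ of $n(\rho')$, as required.

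By Lemmas \ref{moves}(b) and \ref{counit}, all shapes of irreducible representations lie in $\cN$.

{\it Shapes with $\sigma=\Theta$.} A sequence of moves from $\epsilon$ that ends with $\sigma=\Theta$ contains no move at an ascent, since such moves decrease $l(\sigma)$ and no move increases it. So it only involves $\pi_j$ with $j\in X$. For these, $\pi_j$ restricts to a multiple of $\epsilon$, because $E_j,F_j,K_j^{\pm1}\in\cB$. Hence $\pi_j*\chi_z\simeq\chi_{s_j(z)}*\pi_j$ restricts to a multiple of a character. The irreducible representations with $\sigma=\Theta$ are therefore the $\chi_z$.

{\it Existence and uniqueness.} Let $n=[\sigma,t]\in\cN$. We use downward induction on $l(\sigma)$. If $n$ has no descents, then $n=zn_0z^{-1}$ by Proposition \ref{classical}(c), and $\chi_z$ has shape $n$. Any other irreducible representation of this shape is a character $\chi_{z'}$ with $z^{-1}z'\in T^\Theta$. It equals $\chi_z$ on $\C_q[U/K]$ by Lemma \ref{stab}.

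Now let $i$ be a descent of $n$. By Proposition \ref{classical}(b), $n$ is a successor of some $n'\in\cN$. By induction $\rho_{n'}$ exists, and $\pi_i*\rho_{n'}$ has exactly one irreducible summand $\rho_n$ of shape $n$.

Let $\rho$ be any irreducible representation of shape $n$. By Proposition \ref{descent}, $\rho\subseteq\pi_i*\rho'$, where $\rho'$ is irreducible and $n$ is a successor of $n(\rho')$. By Proposition \ref{classical}(b), $n(\rho')=zn'z^{-1}$, where $z=1$ if $\sigma\alpha\ne\alpha$ and $z\in T_i\subseteq T^\sigma$ otherwise. By induction $\rho'\simeq\chi_z*\rho_{n'}$. Since $s(z)=z^{-1}$, it follows that $\chi_z*\rho\subseteq\pi_i*\rho_{n'}$. Lemma \ref{stab} now gives $\rho\simeq\chi_z*\rho\simeq\rho_n$.

The identification of $\cN$ with the set of leaves is Proposition \ref{classical}(a).
\end{proof}

Every $\rho_n$ arises from a character by successive ascents. By Proposition \ref{ascent} with $A=\mathbb A$, it is irreducible on $\mathbb A$. Its shape only depends on the restriction to $\mathbb A$, so these restrictions are mutually inequivalent. Together with Lemma \ref{counit}, this proves Lemma \ref{rich}, and with it Theorem \ref{algthm}.

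\begin{rem}
{\bf (a)} The set $\cN$ depends neither on $q$ nor on the parameters of $\cB$, up to translation by a central element. Its $T$-orbits correspond to the orbits of the real form $G_0$ on the full flag variety of $G$.

{\bf (b)} For $\SU(N)/\mathrm{SO}(N)$, the set $\cN$ can be identified with the symmetric monomial matrices in $\SU(N)$. For $N=2$ these form a circle and two points, matching the characters and the two infinite dimensional representations found in \cite{P}. For $(U\times U)/U$ one obtains the normalizer of $T$ in $U$, in agreement with \cite{S}.
\end{rem}

\section{Symmetric subgroups of Levi subgroups}

We now combine Theorem \ref{main} with the known results on flag manifolds. For $S\subseteq\Sigma$, let $K_S\subseteq U$ be the compact Levi subgroup and $K_S^0$ its semisimple part, which is simply connected. Let $W^S$ be the set of minimal representatives of $W/W_S$.

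Choose a Satake diagram on $S$, with coideal $\cB\subseteq U_q(\mathfrak k_S^0)$, involution $\theta$ of $K_S^0$ and set $\cN$ as in Theorem \ref{main}. Choose also a closed subgroup $C$ of the center of $K_S$. Put
\[
K=(K_S^0)^\theta C,\qquad L=K_S^0C,\qquad F=K_S^0\cap C .
\]
Then $L$ is a Poisson-Lie subgroup of $U$, the subgroup $K$ is coisotropic, and $F$ is a finite central subgroup of $K_S^0$. Let $\C_q[U/K]$ be the span of the $u(\xi,m)$ with $m$ fixed by $\cB$ and by $C$. It is a left coideal $*$-subalgebra of $\C_q[U]$. Let $\res:\C_q[U]\to\C_q[K_S^0]$ be the restriction map, and let $\mathcal T\subseteq T$ be a transversal for $T/(T\cap L)$.

We use the following results of \cite[Prop. 1.2, Thm. 2.2]{NT}, which extend \cite{SD,St}. Let $\mathcal S_w$ be the Schubert leaf of $U$ attached to $w$. For $(w,t)\in W^S\times\mathcal T$, the leaves $\mathcal S_wt$ project symplectomorphically onto the leaves of $U/L$, and each leaf of $U/L$ occurs once. The representations $\pi_w*\chi_t$ are irreducible and mutually inequivalent on $\C_q[U/L]$.

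\begin{thm}\label{levi}
The symplectic leaves of $U/K$ and the equivalence classes of irreducible $*$-representations of $\C_q[U/K]$ are both parametrized by $W^S\times\mathcal T\times\cN/F$. The triple $(w,t,n)$ corresponds to the leaf $\mathcal S_wt\,\mathcal L_n$, where $\mathcal L_n$ is the leaf of $L/K$ through the image of $n$, and to the representation
\[
\pi_w*\chi_t*(\rho_n\circ\res).
\]
\end{thm}
\begin{proof}
Put $B=\C_q[K_S^0/(K_S^0)^\theta]$. An element $z\in F$ acts on $\cN$ by multiplication with $z\theta(z)^{-1}$. So $F'=F/(F\cap(K_S^0)^\theta)$ acts freely on $\cN$. It is the deck group of the Poisson covering $K_S^0/(K_S^0)^\theta\to L/K$, and the leaves of $L/K$ are therefore the $\mathcal L_n$ with $n\in\cN/F$.

The multiplication map $\mathcal S_wt\times L/K\to U/K$ is an injective Poisson immersion, and its images for $(w,t)\in W^S\times\mathcal T$ partition $U/K$. So each set $\mathcal S_wt\,\mathcal L_n$ is open in a leaf, and these sets partition $U/K$. As leaves are connected, these sets are exactly the leaves.

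By Theorem \ref{algthm}, the action of $F$ on $B$ factors through $F'$. Take $n_1,n_2\in\cN$ in different $F$-orbits. By Theorem \ref{main}, the representations $\chi_z*\rho_{n_k}$ ($z\in F'$, $k=1,2$) are irreducible and mutually inequivalent. Given operators $\Gamma_1,\Gamma_2$, the density theorem provides a net in $B$ converging weakly to $\Gamma_k$ in every $\chi_z*\rho_{n_k}$. Averaging it over $F'$ shows that $\rho_{n_1}$ and $\rho_{n_2}$ are irreducible and inequivalent on the fixed algebra $B^F$. By Lemma \ref{extend} and \cite[Prop. 2.10.2]{D}, the $\rho_n$ with $n\in\cN/F$ exhaust the irreducible representations of $B^F$.

Next, $\res$ maps $\C_q[U/K]$ onto $B^F$. Indeed, consider an irreducible $U_q(\mathfrak k_S^0)$-module on which $F$ acts trivially. Its highest weight extends to some $\mu\in P$ that is trivial on $C$. In the irreducible $U_q(\mathfrak g)$-module with extremal weight $\mu$, the vector $v_\mu$ generates a copy of the given module, and $C$ acts trivially on this copy.

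For a representation $\rho$ of $B^F$, put $\rho^{w,t}=\pi_w*\chi_t*(\rho\circ\res)$. On the subalgebra $\C_q[U/L]$ this equals $(\pi_w*\chi_t)\otimes1$. Hence an intertwiner between $\rho^{w,t}$ and $\rho'^{w',t'}$ vanishes unless $(w,t)=(w',t')$, in which case it has the form $1\otimes\Gamma$. By Lemma \ref{slice} and the surjectivity of $\res$, the operator $\Gamma$ intertwines $\rho$ and $\rho'$. So the representations in the theorem are irreducible and mutually inequivalent. The same argument shows that every subrepresentation of $\rho^{w,t}$ comes from a subrepresentation of $\rho$.

Finally, by Lemma \ref{extend} and \cite[Prop. 2.10.2]{D}, each irreducible representation of $\C_q[U/K]$ is contained in some $\pi_w*\pi_{w'}*\chi_{t'}$ with $w\in W^S$ and $w'\in W_S$. Write $w'(t')=tt_1z$ with $t\in\mathcal T$, $t_1\in T\cap K_S^0$ and $z\in C$. The representation is then equivalent to $\pi_w*\chi_t*(\chi_{t_1}*\pi_{w'})*\chi_z$. The last factor has no effect on $\C_q[U/K]$, and the bracket factors through $\res$. So it is of the form $\rho^{w,t}$, and its irreducible subrepresentations occur in our list.
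\end{proof}

\begin{rem}
For $S=\Sigma$ and $C=1$, Theorem \ref{levi} is Theorem \ref{main}. For $\theta=\id$, the set $\cN$ is a point and $K=L$ runs over all closed Poisson-Lie subgroups. The theorem then reduces to the classification of \cite{NT} that was used in its proof. The choices $C=Z(K_S)$ and $C=1$ in that case give the spaces $U/K_S$ and $U/K_S^0$ of \cite{St}.
\end{rem}

\end{document}
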